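\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}

\newcommand{\kk}{{\Bbbk}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\Db}{{\mathbf D}^b}
\newcommand{\bx}{\boxtimes}
\newcommand{\op}{{\mathrm{op}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Cone}{Cone}
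\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\coh}{coh}

\title{Weak factorization for categorical resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the smooth compactifications of a DG-category up to categorical blowups and blowdowns by an analogue of the Whitehead torsion. As an application, in characteristic $0$ any two geometric categorical resolutions of a proper scheme that universally present its bounded derived category as a Verdier quotient are dominated by a third one, their gluing. This characterizes the Kuznetsov--Lunts resolution up to blowups and blowdowns. For general DG-categories weak factorization fails.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A singular variety has many resolutions, and much of their usefulness comes from the fact that they can be compared. By Hironaka's theorem any two are dominated by a third, and by the weak factorization theorem~\cite{AKMW} they are joined by a chain of smooth blowups and blowdowns.

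Kuznetsov and Lunts~\cite{KL} proved that every separated scheme of finite type in characteristic $0$ has a categorical resolution. Their construction depends on a sequence of blowups and on a sequence of integers, and there are other resolutions of a quite different nature, such as those given by sheaves of algebras~\cite{VdB}. It was expected that all resolutions contain a common minimal one~\cite{BO,Ku}, but Hu and Schimpf~\cite{HS} have shown that this is false. In this paper we compare resolutions from the other side, by asking when two of them are contained in a third.

The question makes sense in a more general setting. A {\sf category} will mean a small idempotent complete pretriangulated DG-category over a field $\kk$, and a {\sf functor} will mean a quasifunctor. A functor $q:\cC\to\cD$ is a {\sf localization} if it identifies $\cD$ with the idempotent completion of $\cC/\Ker q$. We write $\Db(Y)$ for the standard enhancement of $\Db(\coh(Y))$.

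\begin{defi}[cf.~\cite{E1}]\label{comp}
A {\sf compactification} of a category $\cD$ is a localization $q:\cC\to\cD$ with $\cC$ smooth and proper. Its kernel is denoted by $\cN$.
\end{defi}

If $Y$ is a proper scheme, the compactifications of $\Db(Y)$ are exactly the proper categorical resolutions of $Y$ whose pushforward is a localization (Lemma~\ref{res}). The localization property was part of the original notion of Bondal and Orlov~\cite{BO}.

\begin{defi}\label{blowup}
A compactification $q':\cC'\to\cD$ is a {\sf blowup} of $q:\cC\to\cD$ if there is a localization $r:\cC'\to\cC$ with $qr\cong q'$. Two compactifications are {\sf equivalent} if they are joined by a finite chain of blowups and blowdowns. They are {\sf comparable} if there are functors between them in both directions which commute with the functors to $\cD$.
\end{defi}

For a blowup the left adjoint $r^L$ is fully faithful and $\cC'=\langle\Ker r,\,r^L(\cC)\rangle$, as in Orlov's blowup formula. In particular, equivalent compactifications are comparable.

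To state the result for schemes we need two conditions. We call a smooth and proper category {\sf geometric} if it has a semiorthogonal decomposition in which each component is a semiorthogonal component of $\Db(\coh(\Lambda))$ for some coherent sheaf of algebras $\Lambda$ on a separated scheme of finite type. This includes the admissible subcategories of smooth proper varieties and all their gluings. We call a compactification $\cC$ of $\Db(Y)$ {\sf complete} if for every smooth projective $Z$ every functor $\Db(Z)\to\Db(Y)$ lifts to $\cC$. Equivalently, $\Db(Z\times Y)$ is a Verdier quotient of $\Perf(\Db(Z)\otimes\cC)$, with no need to add direct summands.

\begin{theo}\label{main}
Let $Y$ be a separated scheme of finite type over a field of characteristic~$0$.
\begin{enumerate}
\item Any two complete geometric compactifications $\cC_1,\cC_2$ of $\Db(Y)$ have a common blowup, which is a gluing of $\cC_1$ and $\cC_2$.
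\item If $Y$ is proper, a geometric compactification is equivalent to the Kuznetsov--Lunts resolution if and only if it is complete.
\end{enumerate}
\end{theo}

Here and below the integer parameters of the Kuznetsov--Lunts construction are chosen as in Efimov's paper~\cite{E1}, where the pushforward is proved to be a localization. Other complete geometric compactifications are the resolutions by algebras $\mathcal{E}nd(\cO_Y\oplus M)$, the usual resolutions of varieties of klt type, and the twists of all these by autoequivalences of $\Db(Y)$.

Theorem~\ref{main} is deduced from a classification which holds for every category and over every field. Put
\begin{equation*}
\cA\bx\cB:=\Perf(\cA^\op\otimes\cB).
\end{equation*}
To a pair of compactifications of $\cD$ we attach its {\sf torsion}
\begin{equation*}
\tau(\cC_1,\cC_2)\in K_{-1}(\cN_1\bx\cN_2),
\end{equation*}
and to a single compactification its {\sf Whitehead group}
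\begin{equation*}
\Wh(\cC):=\Ker\Big(K_{-1}(\cN\bx\cN)\to K_{-1}(\cC\bx\cN)\oplus K_{-1}(\cN\bx\cC)\Big).
\end{equation*}

\begin{theo}\label{crit}
For two compactifications $\cC_1,\cC_2$ of a category $\cD$ the following conditions are equivalent:
\begin{enumerate}
\item $\cC_1$ and $\cC_2$ are equivalent;
\item $\tau(\cC_1,\cC_2)=0$;
\item some gluing of $\cC_1$ and $\cC_2$ is a common blowup of them;
\item there is a smooth, possibly nonproper, category $\cB$ with localizations $r_i:\cB\to\cC_i$ such that $q_1r_1\cong q_2r_2$.
\end{enumerate}
\end{theo}

\begin{theo}\label{class}
Let $\cC$ be a compactification of $\cD$. The map $\cC'\mapsto\tau(\cC,\cC')$ is a bijection from the set of equivalence classes of compactifications comparable with $\cC$ onto $\Wh(\cC)$. Each of these classes contains a gluing of two copies of $\cC$.
\end{theo}

Comparability itself is a condition on two classes in $K_0$ (Remark~\ref{k0}). So the factorization problem is governed entirely by $K$-theory, and weak factorization always implies domination by a single compactification. The torsion does not always vanish.

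\begin{theo}\label{fail}
Over every field $\kk$ there is a category $\cD$ with a family of pairwise inequivalent compactifications indexed by the elements of $\kk$, each of which has a full exceptional collection and is essentially surjective onto $\cD$.
\end{theo}

The proofs go as follows. The diagonal bimodule of $\cC_1$ gives a lift of the diagonal of $\cD$ to $\cC_1\bx\cD$, and that of $\cC_2$ gives a lift to $\cD\bx\cC_2$. The torsion is the obstruction to patching these two lifts into one bimodule, that is, into a functor $F:\cC_1\to\cC_2$. When $F$ exists, we glue $\cC_1$ and $\cC_2$ along it. The two obvious projections of the gluing are not compatible over $\cD$, but they become compatible after one of them is mutated. Conversely, a bimodule $M$ over $\cC$ that vanishes over $\cD$ defines a new compactification, the gluing along $\id\oplus M$, and all values of the torsion arise in this way. Finally, for $\cD=\Db(Y)$ we show that $K$-theory with coefficients in the kernel $\cN$ behaves like $K$-theory of coherent sheaves. Resolution of singularities then forces $\Wh(\cC)=0$.

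\medskip

We now compare this with the literature. Compactifications were introduced by Efimov~\cite{E1}. Zigzags of compactifications were considered by C\^ot\'e and Kartal~\cite{CK}, who left open whether any two compactifications are joined by one. Theorem~\ref{fail} gives a negative answer, and Theorem~\ref{crit} gives the exact condition. For two Fukaya--Seidel categories of one Weinstein manifold they constructed a smooth category as in Theorem~\ref{crit}(4), whose properness they could not establish. By that theorem it can be replaced by a proper one.

Several ideas used below come from elsewhere. Efimov~\cite{E2} interpreted the class of the diagonal in $K_0$ as a Wall finiteness obstruction, and our torsion is a corresponding analogue of the Whitehead torsion (see Appendix~\ref{app}). The patching is modelled on that of Milnor and Thomason. Lemma~\ref{gen} is the usual induction behind the weight complex of Gillet and Soul\'e~\cite{GS}. The gluing along $\id\oplus M$ is a noncommutative projective bundle; such bundles are used to compactify tensor algebras in~\cite{HSW}.

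Our results concern domination only. They do not prove the conjecture of Bondal and Orlov that flops induce derived equivalences. The components added by a categorical blowup need not have smaller dimension, and we do not claim that the functors are linear over $Y$. We also do not know whether, for a geometric compactification of $\Db(Y)$, essential surjectivity alone implies completeness.

\section{Preliminaries on DG-categories}

The field $\kk$ is arbitrary until Section~\ref{s-sch}. All $\Hom$'s are complexes, and all limits and colimits are homotopy ones. For Morita theory we refer to~\cite{To,TV}.

\subsection{Bimodules}

Let $\bD(\cA)$ be the derived category of $\cA$. A functor $G:\cA\to\cA'$ extends to a functor $\bD(\cA)\to\bD(\cA')$, denoted by the same letter. Its right adjoint $G^R$ is the restriction of scalars. Both are continuous, that is, commute with direct sums.

We identify $\bD(\cA\bx\cB)$ with the category of continuous functors $\bD(\cA)\to\bD(\cB)$, so that the pair $(a,b)$ corresponds to $\Hom(a,-)\otimes b$. Then for $G:\cA\to\cA'$ and $H:\cB\to\cB'$ we have
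\begin{equation}\label{push}
(G\bx H)(K)=H\circ K\circ G^R .
\end{equation}
The category $\cA$ is smooth if $\id\in\cA\bx\cA$. If $\cA$ is smooth and proper, then $\cA\bx\cB$ is the category of functors $\cA\to\cB$. Functors between smooth and proper categories have both adjoints. There is also a natural equivalence
\begin{equation}\label{swap}
(\cA\bx\cB)^\op\cong\cB\bx\cA .
\end{equation}

\subsection{Localizations}

We will use the following standard facts. In (L2)--(L4), $q:\cA\to\cB$ is a localization with kernel $\cN$.

\begin{itemize}
\item[(L1)] A functor $q:\cA\to\cB$ is a localization if and only if $q^R$ is fully faithful and its image is the right orthogonal to a set of objects of $\cA$. This set then generates the kernel $\cN$, and the fiber of $\id\to q^Rq$ takes values in $\bD(\cN)$. See~\cite{Ne}.
\item[(L2)] For every $\cE$ the functors $\cE\bx\cA\to\cE\bx\cB$ and $\cA\bx\cE\to\cB\bx\cE$ are localizations with kernels $\cE\bx\cN$ and $\cN\bx\cE$. See~\cite{Dr}.
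\item[(L3)] Every isomorphism $q(a)\cong q(a')$ is represented by a roof $a\leftarrow a''\to a'$ in which both arrows have cones in $\cN$.
\item[(L4)] There is a natural fiber sequence $K(\cN)\to K(\cA)\to K(\cB)$ of nonconnective $K$-theory spectra~\cite{Sch,BGT}. Let $\partial:K_0(\cB)\to K_{-1}(\cN)$ be its boundary map. By Thomason's theorem on dense subcategories~\cite{Th}, an object $b\in\cB$ is isomorphic to some $q(a)$ if and only if $\partial[b]=0$.
\end{itemize}

\begin{remark}\label{k0}
Let $\cC_1,\cC_2$ be compactifications of $\cD$. By (L2) and (L4), the functor $q_1$ factors through $q_2$ if and only if $[q_1]\in K_0(\cC_1\bx\cD)$ comes from $K_0(\cC_1\bx\cC_2)$.
\end{remark}

\subsection{The gluing}\label{ss-glu}

Let $F_1:\cC_1\to\cE$ and $F_2:\cC_2\to\cE$ be functors between smooth and proper categories. The gluing of $\cC_1$ and $\cC_2$ along the bimodule $\Hom(F_1x,F_2y)$, as defined in~\cite[\S4]{KL}, has as objects the triples
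\begin{equation*}
(x,y,\varphi),\qquad x\in\cC_1,\quad y\in\cC_2,\quad\varphi:F_1x\to F_2y .
\end{equation*}
The complex of morphisms from $(x,y,\varphi)$ to $(x',y',\varphi')$ is
\begin{equation}\label{hom}
\Hom(x,x')\times_{\Hom(F_1x,F_2y')}\Hom(y,y').
\end{equation}
The gluing is smooth and proper, and it has a semiorthogonal decomposition with components $\cC_1$ and $\cC_2$. Its derived category consists of the same triples with $x\in\bD(\cC_1)$ and $y\in\bD(\cC_2)$. All this is proved in~\cite[\S4]{KL}.

\section{The torsion}\label{s-tor}

In this section $q_i:\cC_i\to\cD$, $i=1,2$, are compactifications with kernels $\cN_i$.

\subsection{Patching of bimodules}

Consider the fiber product
\begin{equation*}
\cP_{12}:=(\cC_1\bx\cD)\times_{\cD\bx\cD}(\cD\bx\cC_2).
\end{equation*}
Its objects are pairs $(a,b)$ together with an isomorphism between their images in $\cD\bx\cD$. We omit this isomorphism from the notation.

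\begin{lemma}\label{patch}
The natural functor $\cC_1\bx\cC_2\to\cP_{12}$ is a localization with kernel $\cN_1\bx\cN_2$.
\end{lemma}

\begin{proof}
The localizations $q_1^\op$ and $q_2$ act on the two factors of $\cC_1^\op\otimes\cC_2$. They define commuting continuous localization endofunctors $L_1,L_2$ of $\bD(\cC_1\bx\cC_2)$. Put $\Gamma_i=\Fib(\id\to L_i)$ and
\begin{equation*}
LK=L_1K\times_{L_1L_2K}L_2K .
\end{equation*}
The fiber of $K\to LK$ is $\Gamma_1\Gamma_2K$. It lies in $\bD(\cN_1\bx\cN_2)$: this holds for representable $K$ by (L1), and hence for all $K$ by continuity. On the other hand, $LK$ is right orthogonal to $\cN_1\bx\cN_2$, since all three terms of the fiber product are. So for $K',K\in\cC_1\bx\cC_2$ the morphisms from $K'$ to $K$ in the quotient by $\cN_1\bx\cN_2$ are given by
\begin{equation*}
\Hom(K',LK)=\Hom(K',L_1K)\times_{\Hom(K',L_1L_2K)}\Hom(K',L_2K).
\end{equation*}
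The right side is the complex of morphisms between the images of $K'$ and $K$ in $\cP_{12}$. Thus the quotient embeds fully faithfully into $\cP_{12}$.

Let $\cP'\subset\cP_{12}$ be the thick subcategory generated by the image. We have to show that it contains every object $(a,b)$. It contains $(n,0)$ for $n\in\cN_1\bx\cD$, because $\cN_1\bx\cC_2\to\cN_1\bx\cD$ is a localization. Replacing $(a,b)$ by its sum with its shift, we may assume by (L4) that $b$ is the image of some $K\in\cC_1\bx\cC_2$. Then $a$ and $q_2K$ have isomorphic images in $\cD\bx\cD$. A roof representing this isomorphism joins $(a,b)$ to the image of $K$ by two morphisms whose cones have the form $(n,0)$. Hence $(a,b)\in\cP'$.
\end{proof}

\subsection{Comparison functors}

By smoothness of $\cC_i$ and formula~\eqref{push}, we have perfect bimodules
\begin{equation*}
q_1=(\id\bx q_1)(\id_{\cC_1})\in\cC_1\bx\cD,\qquad
q_2^R=(q_2\bx\id)(\id_{\cC_2})\in\cD\bx\cC_2 .
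\end{equation*}
Their images in $\cD\bx\cD$ are $q_1q_1^R$ and $q_2q_2^R$, and the counits identify both with $\id_\cD$. This defines an object
\begin{equation*}
\delta_{12}=(q_1,q_2^R)\in\cP_{12}.
\end{equation*}

\begin{defi}
The {\sf torsion} of the pair is $\tau(\cC_1,\cC_2):=\partial[\delta_{12}]\in K_{-1}(\cN_1\bx\cN_2)$, where $\partial$ is the boundary map of the localization of Lemma~\ref{patch}.
\end{defi}

\begin{defi}
A functor $F:\cC_1\to\cC_2$ is a {\sf comparison functor} if $q_2F\cong q_1$ and $q_2$ takes the unit $\eta:\id\to FF^L$ to an isomorphism.
\end{defi}

\begin{lemma}\label{compar}
A comparison functor exists if and only if $\tau(\cC_1,\cC_2)=0$.
\end{lemma}

\begin{proof}
By (L4) the torsion vanishes if and only if $\delta_{12}$ lifts to $\cC_1\bx\cC_2$. A lift is a functor $F:\cC_1\to\cC_2$ with isomorphisms $\alpha:q_2F\to q_1$ and $\beta:Fq_1^R\to q_2^R$ for which the two compositions
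\begin{equation*}
q_2Fq_1^R\xrightarrow{\ \alpha\ }q_1q_1^R\to\id,\qquad
q_2Fq_1^R\xrightarrow{\ \beta\ }q_2q_2^R\to\id
\end{equation*}
agree. This condition says that $\beta$ is adjoint to the first composition. So $\beta$ is determined by $(F,\alpha)$, and the only question is whether it is invertible.

For $y\in\cC_2$ and $d\in\bD(\cD)$, the morphism $\beta$ induces the map
\begin{equation*}
\Hom(q_1F^Ly,d)=\Hom(y,Fq_1^Rd)\to\Hom(y,q_2^Rd)=\Hom(q_2y,d).
\end{equation*}
Evaluating it on the identity of $q_1F^Ly$, we see that it is the composition with
\begin{equation*}
q_2y\xrightarrow{\ q_2(\eta)\ }q_2FF^Ly\xrightarrow{\ \alpha\ }q_1F^Ly .
\end{equation*}
Thus $\beta$ is invertible if and only if $q_2(\eta)$ is.
\end{proof}

\begin{lemma}\label{roof}
Let $\cB$ be a smooth category with localizations $r_i:\cB\to\cC_i$ such that $q_1r_1\cong q_2r_2$. Then $\tau(\cC_1,\cC_2)=0$. In particular, the torsion vanishes if one of the $\cC_i$ is a blowup of the other.
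\end{lemma}

\begin{proof}
Put $p=q_1r_1\cong q_2r_2$ and $F=(r_1\bx r_2)(\id_\cB)=r_2r_1^R$. Since $\cB$ is smooth, $F\in\cC_1\bx\cC_2$. The counits of $r_1$ and $r_2$ give isomorphisms
\begin{equation*}
q_2F\cong q_1r_1r_1^R\cong q_1,\qquad Fq_1^R=r_2p^R\cong r_2r_2^Rq_2^R\cong q_2^R .
\end{equation*}
Both resulting morphisms $q_2Fq_1^R=pp^R\to\id$ are the counit of $p$. So $F$ lifts $\delta_{12}$.
\end{proof}

\subsection{The common blowup}

Let $F:\cC_1\to\cC_2$ be a comparison functor. Denote by $\cC_1\times_F\cC_2$ the gluing with objects $(x,y,\varphi:Fx\to y)$. Define functors from it to $\cC_1$ and $\cC_2$ by
\begin{equation*}
r_1(x,y,\varphi)=x\sqcup_{F^LFx}F^Ly,\qquad r_2(x,y,\varphi)=y .
\end{equation*}
The pushout is taken along the counit $\varepsilon:F^LFx\to x$ and the morphism $F^L(\varphi)$.

\begin{prop}\label{common}
The functors $r_1,r_2$ are localizations and $q_1r_1\cong q_2r_2$. Thus $\cC_1\times_F\cC_2$ is a common blowup of $\cC_1$ and $\cC_2$. Moreover, $\Ker r_1\cong\cC_2$ and $\Ker r_2\cong\cC_1$.
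\end{prop}

\begin{proof}
By~\eqref{hom}, the functor $y\mapsto(0,y,0)$ is a fully faithful left adjoint of $r_2$. Hence $r_2$ is a localization. Its kernel consists of the triples $(x,0,0)$.

Let $j(x')=(x',Fx',\id)$. By~\eqref{hom} and adjunction,
\begin{equation*}
\Hom((x,y,\varphi),j(x'))=\Hom(x,x')\times_{\Hom(F^LFx,x')}\Hom(F^Ly,x'),
\end{equation*}
so $r_1$ is left adjoint to $j$. Formula~\eqref{hom} also shows that $j$ is fully faithful. Hence $r_1$ is a localization, and its kernel is the left orthogonal of $j(\cC_1)$. The right adjoint of $j$ is $(x,y,\varphi)\mapsto x$, so the right orthogonal of $j(\cC_1)$ is $\cC_2$. The two orthogonals of an admissible subcategory are equivalent, so $\Ker r_1\cong\cC_2$.

Finally, apply $q_2$ to the identity $F\varepsilon\circ\eta F=\id$. Since $q_2(\eta)$ is invertible and $q_2F\cong q_1$, we find that $q_1(\varepsilon)$ is invertible. Therefore $q_1$ inverts the natural morphism $F^Ly\to r_1(x,y,\varphi)$, and
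\begin{equation*}
q_1r_1\cong q_1F^Lr_2\cong q_2FF^Lr_2\cong q_2r_2 .\qedhere
\end{equation*}
\end{proof}

\section{The classification of compactifications}

\subsection{The Whitehead group}

Fix a compactification $\cC_0$, and let $\cC_i,\cC_j,\dots$ be comparable with it. Put
\begin{equation*}
W_{ij}=\Ker\Big(K_{-1}(\cN_i\bx\cN_j)\to K_{-1}(\cC_i\bx\cN_j)\oplus K_{-1}(\cN_i\bx\cC_j)\Big),
\end{equation*}
so that $W_{00}=\Wh(\cC_0)$. By a {\sf functor over $\cD$} we mean a functor $G:\cC_i\to\cC_{i'}$ with an isomorphism $q_{i'}G\cong q_i$. Such a functor takes $\cN_i$ to $\cN_{i'}$.

\begin{lemma}\label{transport}
Let $G:\cC_i\to\cC_{i'}$ and $H:\cC_j\to\cC_{j'}$ be functors over $\cD$. The induced map $W_{ij}\to W_{i'j'}$ does not depend on $G$ and $H$, and it is an isomorphism.
\end{lemma}

\begin{proof}
Let $G'$ be another choice for $G$. The objects $G,G'\in\cC_i\bx\cC_{i'}$ have isomorphic images in $\cC_i\bx\cD$. So they are joined by a roof whose cones are functors $\cC_i\to\cN_{i'}$. By additivity, the difference of the two maps
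\begin{equation*}
K_{-1}(\cN_i\bx\cN_j)\to K_{-1}(\cN_{i'}\bx\cN_j)
\end{equation*}
induced by $G$ and $G'$ factors through the natural map to $K_{-1}(\cC_i\bx\cN_j)$. Hence it vanishes on $W_{ij}$. The same argument applies to $H$. In particular, endofunctors over $\cD$ act on $W_{ij}$ as the identity, so functors in the opposite direction give the inverse map.
\end{proof}

From now on all the groups $W_{ij}$ are identified with $\Wh(\cC_0)$.

\begin{prop}\label{cocycle}
The torsion $\tau_{ij}=\tau(\cC_i,\cC_j)$ belongs to $W_{ij}$, and
\begin{equation*}
\tau_{ij}=\tau_{il}+\tau_{lj}.
\end{equation*}
\end{prop}

\begin{proof}
By naturality of the boundary map, the images of $\tau_{ij}$ in $K_{-1}(\cC_i\bx\cN_j)$ and $K_{-1}(\cN_i\bx\cC_j)$ are the obstructions to lifting $q_i$ and $q_j^R$, separately, to $\cC_i\bx\cC_j$. Any functor $\cC_i\to\cC_j$ over $\cD$ lifts $q_i$. The right adjoint of any functor $\cC_j\to\cC_i$ over $\cD$ lifts $q_j^R$. So both images vanish.

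Choose functors $G_i:\cC_i\to\cC_0$ over $\cD$. They induce functors $\cP_{ij}\to\cP_{00}$ which take $\delta_{ij}$ to $(a_i,b_j)$, where
\begin{equation}\label{ab}
a_i=q_iG_i^R\in\cC_0\bx\cD,\qquad b_j=G_jq_j^R\in\cD\bx\cC_0 .
\end{equation}
The image of each $a_i$ and of each $b_j$ in $\cD\bx\cD$ is identified with $\id_\cD$ by the corresponding counit. Thus $\tau_{ij}=\partial[(a_i,b_j)]$ in $\Wh(\cC_0)$.

Represent the identity of $\id_\cD$ by a roof $a_i\leftarrow a\to a_l$ with cones $n,n'\in\cN_0\bx\cD$. Then in $K_0(\cP_{00})$ we have
\begin{equation*}
[(a_i,b_j)]-[(a_l,b_j)]=[(n,0)]-[(n',0)].
\end{equation*}
Hence $\tau_{ij}-\tau_{lj}$ does not depend on $j$. For $j=l$ it equals $\tau_{il}$, because $\delta_{ll}$ is the image of $\id_{\cC_l}$ and so $\tau_{ll}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
The implication $(2)\Rightarrow(3)$ follows from Lemma~\ref{compar} and Proposition~\ref{common}. Clearly $(3)$ implies $(1)$ and $(4)$, and $(4)\Rightarrow(2)$ is Lemma~\ref{roof}. Assume $(1)$. All members of a chain joining $\cC_1$ to $\cC_2$ are comparable, and the torsion of neighbors vanishes by Lemma~\ref{roof}. Proposition~\ref{cocycle} and Lemma~\ref{transport} now give $(2)$.
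\end{proof}

\subsection{Compactifications with a given torsion}

Let $q:\cC\to\cD$ be a compactification, and let $M:\cC\to\cC$ be a functor whose image in $\cD\bx\cD$ vanishes:
\begin{equation}\label{null}
qMq^R=0 .
\end{equation}
Then $qM\in\cN\bx\cD$. Let $\cC_M$ be the gluing of two copies of $\cC$ with objects
\begin{equation*}
(x,y,\varphi),\qquad\varphi=(\varphi_0,\varphi_1):x\to y\oplus My .
\end{equation*}
Define $G:\cC_M\to\cC$ by $G(x,y,\varphi)=\Cone(\varphi_0)$, and put $q_M=qG$.

\begin{prop}\label{real}
The functor $q_M:\cC_M\to\cD$ is a compactification comparable with $\cC$, and
\begin{equation*}
\tau(\cC,\cC_M)=\partial[qM],
\end{equation*}
where $\partial$ is the boundary map of the localization $\cN\bx\cC\to\cN\bx\cD$.
\end{prop}

\begin{proof}
By~\eqref{hom}, the complex of morphisms from $(x,y,\varphi)$ to $(Mz,z,(0,\id))$ is the fiber of the map $\Hom(y,z)\to\Hom(x,z)$ induced by $\varphi_0$. This is $\Hom(\Cone(\varphi_0),z)$. Therefore
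\begin{equation}\label{gr}
G^R(z)=(Mz,z,(0,\id)),\qquad GG^R\cong\id\oplus M[1],
\end{equation}
and the counit $GG^R\to\id$ is the identity on the first summand. By~\eqref{null}, the counit $q_Mq_M^R\to\id$ is an isomorphism. So $q_M^R$ is fully faithful.

Consider the objects
\begin{equation}\label{kergen}
(0,\nu,0),\quad\nu\in\cN,\qquad\text{and}\qquad(c,c,(\id,0)),\quad c\in\cC .
\end{equation}
They lie in $\Ker q_M$, so the image of $q_M^R$ is right orthogonal to them. Conversely, let $(x,y,\varphi)\in\bD(\cC_M)$ be right orthogonal to them. By~\eqref{hom}, the complexes of morphisms to it from the objects~\eqref{kergen} are $\Hom(\nu,y)$ and $\Hom(c,\Fib(\varphi_1))$. Hence $y\cong q^Rd$ for some $d\in\bD(\cD)$, and $\varphi_1$ identifies $x$ with $Mq^Rd$. Then $\varphi_0$ belongs to
\begin{equation*}
\Hom(Mq^Rd,q^Rd)=\Hom(qMq^Rd,d)=0 .
\end{equation*}
Thus $(x,y,\varphi)\cong G^Rq^Rd$. By (L1), $q_M$ is a localization.

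The functors $G$ and $y\mapsto(0,y,0)$ are over $\cD$, so $\cC_M$ is comparable with $\cC$. We compute $\tau(\cC_M,\cC)$ by~\eqref{ab}, with $\cC_0=\cC$. By~\eqref{gr}, the relevant object of $\cP_{00}$ is
\begin{equation*}
(qGG^R,\,q^R)\cong\delta_{00}\oplus(qM,0)[1].
\end{equation*}
Hence $\tau(\cC_M,\cC)=-\partial[qM]$, and the claim follows from Proposition~\ref{cocycle}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
By Proposition~\ref{cocycle}, the equality $\tau(\cC,\cC')=\tau(\cC,\cC'')$ holds if and only if $\tau(\cC',\cC'')=0$. By Theorem~\ref{crit} this means that $\cC'$ and $\cC''$ are equivalent. So the map is well defined and injective.

Let $w\in\Wh(\cC)$. Its image in $K_{-1}(\cN\bx\cC)$ vanishes, so $w=\partial[n]$ for some $n\in\cN\bx\cD$. Regard $n$ as an object of $\cC\bx\cD$. The obstruction to lifting it to $\cC\bx\cC$ is the image of $w$ in $K_{-1}(\cC\bx\cN)$, which also vanishes. So $n\cong qM$ for a functor $M:\cC\to\cC$. This functor satisfies~\eqref{null}, and $\tau(\cC,\cC_M)=w$ by Proposition~\ref{real}.
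\end{proof}

\begin{remark}
In~\cite{E1,CK} the kernel of a compactification is required to be generated by one object. Both of our gluings preserve this property, by Proposition~\ref{common} and by~\eqref{kergen}. So all the results hold with that convention too.
\end{remark}

\section{Categorical resolutions of a scheme}\label{s-sch}

In this section $\kk$ has characteristic $0$, all schemes are separated and of finite type, and $\cD=\Db(Y)$.

\subsection{Resolutions and compactifications}

\begin{lemma}\label{res}
Let $Y$ be proper and let $q:\cC\to\Db(Y)$ be a compactification. Then $q$ has a fully faithful left adjoint $\pi^*$ defined on $\Perf(Y)$, so $\cC$ is a categorical resolution of $Y$ with $\pi_*=q$. If $r:\cC'\to\cC$ is a blowup, the embedding $r^L$ commutes with the functors $\pi^*$ and $\pi_*$.
\end{lemma}

\begin{proof}
For $P\in\Perf(Y)$ the functor $\Hom(P,q(-))$ takes values in $\Perf(\kk)$. Since $\cC$ is smooth and proper, it is corepresented by an object $\pi^*P$. This object is left orthogonal to $\cN$, so
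\begin{equation*}
\Hom(q\pi^*P,qc)\cong\Hom(\pi^*P,c)\cong\Hom(P,qc).
\end{equation*}
The objects $qc$ generate $\Db(Y)$, so the unit $P\to q\pi^*P$ is an isomorphism. The last claim follows from $qr\cong q'$ and $rr^L\cong\id$.
\end{proof}

\subsection{Coherent sheaves with coefficients}

For a category $\cE$ and a scheme $W$ put
\begin{equation*}
G^\cE(W):=K(\cE\bx\Db(W)).
\end{equation*}

\begin{defi}
A category $\cE$ is {\sf good} if
\begin{enumerate}
\item for every closed subscheme $W'\subset W$ the pushforward and the restriction form a fiber sequence $G^\cE(W')\to G^\cE(W)\to G^\cE(W\setminus W')$;
\item $G^\cE_{-1}(W)=0$ for every $W$.
\end{enumerate}
\end{defi}

\begin{lemma}\label{good}
If $\Lambda$ is a coherent algebra on a scheme $S$, then $\Db(\coh(\Lambda))$ is good. Every geometric category is good.
\end{lemma}

\begin{proof}
Let $\cE=\Db(\coh(\Lambda))$, and let $\Lambda_W$ be the pullback of $\Lambda$ to $S\times W$. The exterior product gives a functor
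\begin{equation*}
\Perf(\cE\otimes\Db(W))\to\Db(\coh(\Lambda_W)).
\end{equation*}
It is fully faithful by the K\"unneth formula. Over a perfect field, the exterior product of classical generators of the bounded derived categories of two coherent algebras is again a classical generator~\cite[\S4]{ELS}. So this functor is an equivalence.

Grothendieck duality $\Db(W)^\op\cong\Db(W)$ commutes with closed pushforwards and open restrictions, and $K$-theory does not change on passing to the opposite category. Hence $G^\cE(W)$ is the $K$-theory of $\Db(\coh(\Lambda_W))$, compatibly with these functors. The abelian category $\coh(\Lambda_W)$ is noetherian, so its negative $K$-groups vanish~\cite{Sch}. Condition (1) then follows from Quillen's localization and d\'evissage theorems~\cite{Qu}.

A semiorthogonal decomposition of $\cE$ splits $G^\cE(W)$ into a direct sum, naturally in $W$. So $\cE$ is good if and only if all its components are. This gives the second claim.
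\end{proof}

\begin{lemma}\label{gen}
If $\cE$ is good, the group $G_0^\cE(Y)$ is generated by the images of the groups $G^\cE_0(Z)$ under functors $\Db(Z)\to\Db(Y)$ with $Z$ smooth and projective.
\end{lemma}

\begin{proof}
We use induction on $\dim Y$, starting with the empty scheme. By condition (1) we may assume that $Y$ is reduced. By Chow's lemma and Hironaka's theorem there are a smooth projective scheme $Z$, an open embedding $j:U\to Z$, and a proper morphism $f:U\to Y$ which is an isomorphism over a dense open subset $V\subset Y$. We regard $V$ also as an open subset of $Z$.

Let $\xi\in G_0^\cE(Y)$. Since $G^\cE_{-1}(Z\setminus V)=0$, the restriction $\xi|_V$ extends to a class $\zeta\in G_0^\cE(Z)$. The difference $\xi-f_*j^*\zeta$ vanishes on $V$, so it comes from $G_0^\cE(Y\setminus V)$. The induction hypothesis applies to $Y\setminus V$.
\end{proof}

\begin{cor}\label{surj}
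If $\cC$ is a complete compactification of $\cD$ and $\cE$ is good, then the map $K_0(\cE\bx\cC)\to K_0(\cE\bx\cD)$ is surjective.
\end{cor}

\begin{proof}
All the functors in Lemma~\ref{gen} lift to $\cC$.
\end{proof}

\subsection{Vanishing of the Whitehead group}

The point is that Corollary~\ref{surj} can be applied to the kernel $\cN$ itself, although $\cN$ is in general not smooth.

\begin{prop}\label{van}
If $\cC$ is a complete geometric compactification of $\Db(Y)$, then $\cN$ is good and $\Wh(\cC)=0$.
\end{prop}

\begin{proof}
By (L2) and (L4) there is a fiber sequence
\begin{equation*}
G^\cN(W)\to G^\cC(W)\to G^\cD(W),
\end{equation*}
natural in $W$. The categories $\cC$ and $\cD$ are good by Lemma~\ref{good}. Hence $\cN$ satisfies condition (1), and
\begin{equation*}
G^\cN_{-1}(W)=\Coker\Big(K_0(\cC\bx\Db(W))\to K_0(\cD\bx\Db(W))\Big).
\end{equation*}
By~\eqref{swap} this is the cokernel of $K_0(\Db(W)\bx\cC)\to K_0(\Db(W)\bx\cD)$. It vanishes by Corollary~\ref{surj} with $\cE=\Db(W)$. So $\cN$ is good.

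Corollary~\ref{surj} with $\cE=\cN$ now shows that $K_0(\cN\bx\cC)\to K_0(\cN\bx\cD)$ is surjective. Therefore $K_{-1}(\cN\bx\cN)\to K_{-1}(\cN\bx\cC)$ is injective, and $\Wh(\cC)=0$.
\end{proof}

\subsection{Complete resolutions}

For a smooth projective $Z$ we have $\Db(Z)\bx\Db(Y)\cong\Db(Z\times Y)$. So by (L4) a compactification $\cC$ is complete if and only if the maps
\begin{equation}\label{test}
K_0(\Db(Z)\bx\cC)\to K_0(\coh(Z\times Y))
\end{equation}
are surjective for all such $Z$.

\begin{lemma}\label{kl}
The Kuznetsov--Lunts resolution of a proper scheme $Y$ is a complete geometric compactification of $\Db(Y)$.
\end{lemma}

\begin{proof}
The resolution $\cC$ is built from a chain of blowups $Y_m\to\dots\to Y_0=Y$ with smooth centers $Z_i\subset Y_i$, such that $Z_m:=(Y_m)_{\mathrm{red}}$ is smooth. It is smooth and proper, and it is glued from copies of $\Db(Z_0),\dots,\Db(Z_m)$. For each $i$, the functor $\pi_*$ restricts on one of the copies of $\Db(Z_i)$ to a line bundle twist followed by the pushforward along $Z_i\to Y$. For these facts see~\cite[\S\S5--6]{KL}. By~\cite[\S8]{E1}, $\pi_*$ is a localization. So $\cC$ is a geometric compactification.

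A point of $Y_i$ either lies on $Z_i$ or lifts to $Y_{i+1}$ with the same residue field. Hence the proper morphism $\bigsqcup Z_i\to Y$ is surjective on points with values in any field, and so is its product with $Z$. Every integral closed subscheme of $Z\times Y$ is therefore the birational image of a closed subscheme of some $Z\times Z_i$. Induction on the dimension of the support shows that
\begin{equation*}
\bigoplus_iK_0(\coh(Z\times Z_i))\to K_0(\coh(Z\times Y))
\end{equation*}
is surjective. So~\eqref{test} is surjective too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\cC_1,\cC_2$ be complete and geometric. Both are good, so they are comparable by Corollary~\ref{surj} and Remark~\ref{k0}. By Proposition~\ref{cocycle} their torsion lies in $\Wh(\cC_1)$, which is zero by Proposition~\ref{van}. Theorem~\ref{crit} gives (1).

Completeness is clearly inherited by comparable compactifications. So (2) follows from (1) and Lemma~\ref{kl}.
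\end{proof}

Here are further cases to which the theorem applies.

\begin{example}
Let $Y$ be proper, and let $\Lambda$ be a coherent algebra on $Y$ such that $\Db(\coh(\Lambda))$ is smooth and proper. Suppose that $e\Lambda e\cong\cO_Y$ for an idempotent $e$, as happens for $\Lambda=\mathcal{E}nd(\cO_Y\oplus M)$. Multiplication by $e$ is an exact functor $\coh(\Lambda_Z)\to\coh(Y\times Z)$ with a fully faithful left adjoint, so it is a Serre quotient. By~\cite{Mi} it induces a Verdier quotient of bounded derived categories. Thus $\Db(\coh(\Lambda))$ is a complete geometric compactification.
\end{example}

\begin{example}
By~\cite{klt}, the pushforward along a resolution of a variety of klt type is a Verdier quotient of bounded derived categories. The klt type condition is preserved by products with smooth varieties. So for a resolution $X\to Y$ of a proper variety of klt type, $\Db(X)$ is a complete geometric compactification.
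\end{example}

\begin{example}
If $Y$ is not proper, embed it as an open subscheme in a proper scheme $\bar Y$. The restriction $\Db(Z\times\bar Y)\to\Db(Z\times Y)$ is a Verdier quotient. So every complete compactification of $\Db(\bar Y)$ is also one of $\Db(Y)$.
\end{example}

\subsection{Properties of the common blowup}

A gluing of geometric categories is geometric, and a blowup of a complete compactification is complete. So any finite number of complete geometric compactifications have a common blowup. Since completeness is defined in terms of the category $\Db(Y)$ alone, we also obtain the following.

\begin{cor}
Let $Y,Y'$ be proper schemes with an equivalence of DG-categories $\Db(Y)\cong\Db(Y')$. Then some gluing of their Kuznetsov--Lunts resolutions is a blowup of both, compatibly with the given equivalence.
\end{cor}

Finally, the kernel of a resolution and its relative singularity category $\cC/\Perf(Y)$ depend only on $Y$, up to smooth and proper components.

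\begin{cor}
Let $\cC_1,\cC_2$ be complete geometric resolutions of a proper scheme $Y$, and let $\cC=\cC_1\times_F\cC_2$ be their common blowup, with kernel $\cN$. Then
\begin{gather*}
\cN=\langle\cC_2,\cN_1\rangle=\langle\cC_1,\cN_2\rangle,\\
\cC/\Perf(Y)=\langle\cC_2,\ \cC_1/\Perf(Y)\rangle=\langle\cC_1,\ \cC_2/\Perf(Y)\rangle .
\end{gather*}
\end{cor}

\begin{proof}
We have $\cC=\langle\Ker r_i,\,r_i^L(\cC_i)\rangle$. The first component lies in $\cN$ and is described in Proposition~\ref{common}. The second contains $\Perf(Y)$ by Lemma~\ref{res}.
\end{proof}

\appendix

\section{More on Whitehead groups}\label{app}

Here $\kk$ is again arbitrary. We express $\Wh(\cC)$ as a quotient of a group $K_1$, which explains its name, and then prove Theorem~\ref{fail}.

\subsection{Exceptional collections}

\begin{prop}\label{k1}
Let $q:\cC\to\cD$ be a compactification with a full exceptional collection, and let $I\subset K_0(\cD)$ be the image of $K_0(\cC)$. Assume that $I$ is free and that $I\otimes I\to K_0(\cD\bx\cD)$ is injective. Then
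\begin{equation*}
\Wh(\cC)\cong\Coker\Big(\big(I\otimes K_1(\cD)\big)\oplus\big(K_1(\cD^\op)\otimes I\big)\to K_1(\cD\bx\cD)\Big).
\end{equation*}
\end{prop}

\begin{proof}
Let $\cP$ be the category of Lemma~\ref{patch} for $\cC_1=\cC_2=\cC$. Both $\cP$ and $\cD\bx\cC$ are localizations of $\cC\bx\cC$, so the projection $\cP\to\cD\bx\cC$ is a localization. Its kernel is $\cN\bx\cD$, the same as that of $\cC\bx\cD\to\cD\bx\cD$. Hence there is a Mayer--Vietoris sequence
\begin{multline*}
K_1(\cC\bx\cD)\oplus K_1(\cD\bx\cC)\to K_1(\cD\bx\cD)\to K_0(\cP)\\
\xrightarrow{\ \rho\ }K_0(\cC\bx\cD)\oplus K_0(\cD\bx\cC).
\end{multline*}
Put $L=K_0(\cC)$. The exceptional collection gives $K_*(\cC\bx\cE)=L\otimes K_*(\cE)$ for every $\cE$, and similarly on the other side. So the cokernel in the statement is $\Ker\rho$. By naturality of the boundary map, $\partial$ takes $\Ker\rho$ to $\Wh(\cC)$. We show that this map is bijective.

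Choose a splitting $L=L'\oplus I$, where $L'$ is the image of $K_0(\cN)$. An element of $\Ker\rho\cap\Ker\partial$ is the image of a class in $K_0(\cC\bx\cC)=L\otimes L$ which vanishes in $L\otimes I$ and in $I\otimes L$. Such a class lies in $L'\otimes L'$. It therefore comes from $\cN\bx\cN$ and maps to zero in $K_0(\cP)$. This proves injectivity.

Any $w\in\Wh(\cC)$ vanishes in $K_{-1}(\cC\bx\cC)$, so $w=\partial p$ for some $p\in K_0(\cP)$. By the definition of $\Wh(\cC)$, the two components of $\rho(p)$ lie in $L\otimes I$ and $I\otimes L$. Their images in $I\otimes I$ agree, since they agree in $K_0(\cD\bx\cD)$. So they come from a single element of $L\otimes L$. Subtracting its image from $p$, we obtain an element of $\Ker\rho$ with boundary $w$.
\end{proof}

\subsection{Failure of weak factorization}

\begin{proof}[Proof of Theorem~\ref{fail}]
Let $Q$ be the DG-category with objects $0,1,2$, freely generated by arrows $s,u:0\to1$ and $s',u':1\to2$ of degree $0$ and arrows $h,g:0\to2$ of degree $-1$, with
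\begin{equation*}
dh=u's-s'u,\qquad dg=u'u .
\end{equation*}
The category $\cC=\Perf(Q)$ is smooth and proper and has a full exceptional collection of length three. Let $\cD$ be its localization with kernel generated by the cones of $s$ and $s'$. These two arrows are among the free generators and form a tree, so inverting them amounts to setting them equal to $1$. Thus $\cD=\Perf(A)$, where
\begin{equation*}
A=\kk\langle u,u',h,g\rangle,\qquad dh=u'-u,\qquad dg=u'u .
\end{equation*}
The algebra $A$ is concentrated in nonpositive degrees, and $H^0(A)=\kk[u]/(u^2)$.

For a DG-algebra concentrated in nonpositive degrees, the groups $K_0$ and $K_1$ are those of its zeroth cohomology (see~\cite{Wa}). Hence $K_0(\cD)$ and $K_0(\cD\bx\cD)$ are infinite cyclic, generated by the free modules. So $q$ is essentially surjective, and Proposition~\ref{k1} applies with $I=\mathbb Z$. It gives
\begin{equation*}
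\Wh(\cC)\cong\frac{\big(\kk[u_1,u_2]/(u_1^2,u_2^2)\big)^\times}
{\big(\kk[u_1]/(u_1^2)\big)^\times\cdot\big(\kk[u_2]/(u_2^2)\big)^\times}\cong(\kk,+).
\end{equation*}
The second isomorphism sends $1+au_1+bu_2+cu_1u_2$ to $c-ab$.

By Theorem~\ref{class}, the elements of $\kk$ correspond to pairwise inequivalent compactifications $\cC_M$. Each has a full exceptional collection of length six. Each is essentially surjective onto $\cD$, because $q$ factors through it.
\end{proof}

\end{document}
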